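\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\pa}{\partial}
\newcommand{\rmd}{{\rm d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\T}{\mathbb{T}}

\title{Reversal and islands in steady viscous channel flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, at large Reynolds number, every steady Navier--Stokes flow through a periodic planar channel which is not straight must run backwards somewhere. If the channel and the flow are reflection-symmetric, the flow separates from the walls and has islands, however slight the undulation of the walls may be.
\end{abstract}
\maketitle

Let $h_-<h_+$ be smooth functions on $\T=\mathbb{R}/\mathbb{Z}$. They bound the periodic channel
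\[
D=\{(x,y)\ :\ x\in\T,\ h_-(x)<y<h_+(x)\},
\]
with lower wall $\Sigma_-$ and upper wall $\Sigma_+$. We study the steady viscous flows which carry unit flux through $D$,
\begin{equation}\label{ns}
u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \nabla\cdot u=0,\qquad u|_{\pa D}=0,\qquad \int_{h_-(x)}^{h_+(x)}u_1\,\rmd y=1 .
\end{equation}
The Reynolds number is $1/\nu$. The velocity is smooth and periodic, while the pressure falls by some constant $P$ over each period. We write $u=\nabla^\perp\psi:=(\pa_y\psi,-\pa_x\psi)$, with $\psi=0$ on $\Sigma_-$ and $\psi=1$ on $\Sigma_+$, and set $\omega=\Delta\psi$. On a wall, $\nu\omega$ is the shear stress, and the flow is said to \emph{separate} if this stress takes both signs along that wall. An \emph{island} is a contractible closed streamline.

In a straight channel, Poiseuille flow solves \eqref{ns} for every $\nu$, and all of its particles move forward. We show that no other channel has solutions with this property when $\nu$ is small.

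\begin{theorem}\label{thm1}
Suppose that $h_-$ and $h_+$ are not both constant. There is $\nu_0>0$ such that, for $0<\nu<\nu_0$, every solution of \eqref{ns} has $u_1<0$ somewhere in $D$.
\end{theorem}

With reflection symmetry, we can locate the reversal at the wall and say how small $\nu$ needs to be.

\begin{theorem}\label{thm2}
Let $h_\pm=\pm h$, and let $u$ solve \eqref{ns} with $u_1$ even and $u_2$ odd in $y$. There is a constant $C$, depending only on $\|h\|_{C^3}$ and $\min h$, such that if
\[
\max h-\min h>C\nu^{1/240},
\]
then $u$ separates and has an island.
\end{theorem}

\begin{rem}
Solutions exist for every $\nu>0$, and symmetric ones exist when $h_\pm=\pm h$, by the classical argument of Leray and Hopf (see \cite{G} for the method). They need not be unique. The theorems concern all of them: we assume no bound, no boundary layer expansion and no convergence as $\nu\to0$.
\end{rem}

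Prandtl \cite{P} explained the reversal of slightly viscous flow along a curved wall by means of his boundary layer equation. For wavy channels, it is predicted by matched asymptotics \cite{Sm} and seen in computations \cite{So}. The rigorous theory of steady separation at large Reynolds number has been developed for Prandtl's equation, in which the adverse pressure gradient is prescribed \cite{DM,SWZ,IM,DGIM}. For the full equations, Yoneda \cite{Y} excluded steady ``parallel laminar'' flows near a curved wall, and Chang and Kang \cite{CK} produced separation in unsteady flows in a half-space. To our knowledge, it has been an open problem to deduce from the steady Navier--Stokes equations that a gently curved wall forces reversal. Theorems \ref{thm1} and \ref{thm2} settle this for periodic channels.

Our plan comes from the work of Drivas and Ginsberg \cite{DG} on stable \emph{Euler} flows in symmetric channels, continued in \cite{DGN}. There, a flow without islands solves an overdetermined problem, which makes $\psi$ independent of $x$. The fluid in the troughs of the wall is then at rest, and this violates unique continuation. In our setting, the extra boundary condition is no-slip. It is normally lost to a boundary layer as $\nu\to0$, but we show that it survives if there is no reversal. This makes $\psi$ nearly independent of $x$, and a unique continuation estimate which is uniform in $\nu$ then excludes dead water in the troughs. Related rigidity theorems for $C^2$ Euler flows, and for inviscid limits assumed to be of that class, are in \cite{DN,GXX}. They do not apply here, since no such limit is known to exist.

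\begin{rem}[What is not proved]
Without symmetry we obtain reversal, but we do not show that it comes with islands. The exponent $1/240$ is an artifact of the proof; the formal theory \cite{Sm} suggests $1/3$.
\end{rem}

We turn to the proofs, which treat two situations together for as long as possible.
\begin{itemize}
\item[(A)] $u$ solves \eqref{ns} and $u_1\geq0$. Then $0\leq\psi\leq1$, and so $\omega\geq0$ on $\Sigma_-$ and $\omega\leq0$ on $\Sigma_+$.
\item[(B)] $u$ is as in Theorem \ref{thm2} and does not separate. In this case $D$ will denote the lower half $\{-h<y<0\}$, and $\Sigma_+$ the line $\{y=0\}$, on which $\omega=0$. We double $u$ and $\nu$, so that $\psi=1$ on $\Sigma_+$.
\end{itemize}
With $H=p+\frac12|u|^2$, the equations give
\begin{equation}\label{bern}
\nabla H=\omega\nabla\psi+\nu\nabla^\perp\omega,\qquad u\cdot\nabla\omega=\nu\Delta\omega .
\end{equation}
In case (B), Green's formula yields $\int_D|y|\,\omega=1$. By the maximum principle $\omega$ has one sign, so $\omega>0$ in $D$, and $\psi$ is subharmonic. Thus in both cases $\psi\leq1$, and, again by the maximum principle,
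\begin{equation}\label{paths}
\begin{gathered}
\text{each component in $\overline D$ of $\{\omega<a\}$ or of $\{\omega>a\}$ meets $\pa D$;}\\
\text{for $a\geq0$, those of $\{\omega>a\}$ meet $\Sigma_-$ and those of $\{\omega<-a\}$ meet $\Sigma_+$.}
\end{gathered}
\end{equation}
This way of using the level sets of the vorticity goes back to Amick \cite{A}. Set
\[
K=\int_D\omega^2=\int_D|\nabla u|^2,\qquad Q=\int_D|\omega| .
\]
Then $K\geq c$ by Poincar\'e's inequality, $Q\leq CK^{1/2}$, and the energy identity reads $P=\nu K$. Here and below, $c$ and $C$ depend only on the channel, and in case (B) only on $\|h\|_{C^3}$ and $\min h$. We always take $\nu$ small in terms of these. Discs are taken in the plane, to which $D$ is lifted. We extend $\psi$ by $0$ below $\Sigma_-$, and in case (A) by $1$ above $\Sigma_+$. By the no-slip condition, the extension is $C^{1,1}$.

We start with a crude bound.

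\begin{lemma}\label{crude}
In both cases, $K\leq C\nu^{-3/2}$ and $\|u\|_{C^1}\leq\nu^{-N}$ for a fixed $N$.
\end{lemma}

\begin{proof}
The second bound follows from the first by the $W^{2,3/2}$ and $W^{2,3}$ estimates for the Stokes system \cite{G}.

In case (B), let $S=\T\times(-2a,-a)$, where $3a=\min h$. The $x$-average of $\psi$ is convex in $y$ and vanishes below the wall, so it is nonnegative and $\int_\T|1-\psi|\,\rmd x\leq1$. Since also $\int|y|\omega=1$, both $\psi$ and $\Delta\psi$ are bounded in $L^1$ near $S$. Hence $\|u\|_{L^{3/2}(S)}\leq C$, and $\|u\|^2_{L^2(S)}\leq CK^{1/4}$ by the Gagliardo--Nirenberg inequality. Testing \eqref{ns} with $(f(y),0)$, where $f$ is a bump function supported in $S$, gives $\nu K=P\leq CK^{1/4}$, which is more than enough.

In case (A), we have $\int_{\{\psi<t\}}|\nabla\psi|^4=\int_D(t-\psi)_+\nabla\cdot(|\nabla\psi|^2\nabla\psi)$, and likewise near the upper wall. By Cauchy--Schwarz,
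\begin{equation}\label{L4}
\int_{\{\psi<t\}}|u|^4+\int_{\{\psi>1-t\}}|u|^4\leq Ct^2K\quad(0<t\leq1),\qquad\text{and so}\qquad\int_D|u|^4\leq CK.
\end{equation}
On each vertical line, $u_1\geq0$ has integral one and $\sup|u|^3\leq3\int|u|^2|\pa_yu|\,\rmd y$. Therefore
\begin{equation}\label{third}
\int_Du_1|u|\leq\int_\T\sup_y|u|\,\rmd x\leq CK^{1/3}.
\end{equation}

This does not control $u_2^2$, so we need a test field for which that term has a sign. We claim that there is $f\in C^\infty(\overline D)$ with $\pa_xf\leq0$ and $\int f\,\rmd y=1$ for all $x$. If $D$ contains a horizontal line, take a bump function of $y$. Otherwise, by Sard's theorem, every vertical section is crossed by an open horizontal segment in $D$ whose left endpoint lies on a wall, at a point of nonzero slope. The projections of finitely many such segments and of their integer translates cover $\mathbb{R}$. Start from one segment, pass to one whose projection contains the abscissa of its left endpoint, and repeat until a translate of an earlier segment occurs. This produces $a_0>a_1>\dots>a_J$ with $n:=a_0-a_J\in\mathbb{N}$, and points $(a_j,y_j)$ on walls $h_j\in\{h_-,h_+\}$, such that $h_j'(a_j)\neq0$ and $(a_j,a_{j-1}]\times\{y_j\}\subset D$ for $1\leq j\leq J$. Let $\Theta$ increase smoothly from $0$ to $1$, with $\Theta'$ supported in $(-\ve,\ve)$. Define a bump function $\beta_j$ near $y_j$ by $\beta_j(h_j(a_j+s))\,|h_j'(a_j+s)|=\Theta'(s)$, and put
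\[
f_j=\beta_j(y)\big(1-\Theta(x-a_{j-1})\big)\mathbf{1}_{\{x>a_j-\ve\}} .
\]
For small $\ve$, this function is smooth on the closure of the lifted channel, $\pa_xf_j\leq0$ there, and $\int f_j\,\rmd y=\Theta(x-a_j)-\Theta(x-a_{j-1})$. To obtain $f$, sum over $j$ and over integer translates, and divide by $n$.

The function $\phi=\int_{h_-}^yf$ equals $0$ on $\Sigma_-$ and $1$ on $\Sigma_+$. As in Kato's argument \cite{K}, we cut off $\phi$ and $1-\phi$ in layers of width $\eta$ along the two walls, and let $V$ be $\nabla^\perp$ of the result. Then $V$ has compact support and unit flux, and $|\nabla V|\leq C/\eta$ in the layers, where $\int|u|^2\leq C\eta^2K$. Outside the layers, $-u_2^2\pa_yV_2=u_2^2\pa_xf\leq0$. Testing \eqref{ns} with $V$ and using \eqref{third},
\[
\nu K=-\int_Du\otimes u:\nabla V+\nu\int_D\nabla u:\nabla V\leq CK^{1/3}+C\eta K+C\nu\eta^{-1/2}K^{1/2}.
\]
Taking $\eta$ to be a small multiple of $\nu$ gives $\nu K\leq CK^{1/3}$.
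\end{proof}

Next we describe the streamlines. Let $\sigma(z)$ be the infimum, over all paths in $\overline D$ from $z$ to $\Sigma_-$, of the maximum of $\psi$ along the path. This is the streamfunction with its islands, if there are any, filled in.

\begin{lemma}\label{lines}
The function $\sigma\geq\max(\psi,0)$ is Lipschitz. It is locally constant on the open set $I=\{\sigma>\psi\}\subset D$, and $I$ contains no non-contractible loop. If $t\in(0,1)$ is a regular value of $\psi$, then $C_t:=\{\sigma=\psi=t\}$ is a single non-contractible closed curve, and $N_t:=D\cap\{\sigma<t\}$ is the region between $\Sigma_-$ and $C_t$.
\end{lemma}

\begin{proof}
In case (A), vertical paths show that $\sigma=\psi$ and that $\{\psi<t\}$ and $\{\psi>t\}$ are connected, which gives all the claims. Consider case (B). For a path $\gamma$ from $z'$ to $z$ we have $\sigma(z')\leq\max(\sigma(z),\max_\gamma\psi)$. Hence $\sigma$ is Lipschitz, and locally constant on $I$.

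A regular level set separates $\Sigma_-$ from $\Sigma_+$, so it has a non-contractible component. As $\psi$ is subharmonic, $\psi<t$ between $\Sigma_-$ and any such component. This component is therefore unique, $\sigma<t$ exactly below it, and $\sigma=t$ on it. Inside a contractible component we have $\psi<t$, so $\psi>t$ on a nearby curve surrounding it, and $\sigma>t$ on that component.

Finally, suppose that $I$ contains a non-contractible loop, which we may take to be simple. On it, $\sigma=s$ is constant and $\psi\leq s'<s$. Below it, $\psi\leq\max(s',0)$, so $s\leq\max(s',0)$, that is, $s=0$. Then $\psi$ is nonpositive and nonconstant below the loop, and Hopf's lemma contradicts $\nabla\psi|_{\Sigma_-}=0$.
\end{proof}

In particular $u\cdot\nabla\sigma=0$ almost everywhere, and the coarea formula reads $\int_DF|\nabla\sigma|=\int_0^1\oint_{C_t}F\,\rmd s\,\rmd t$. Since $\int_{\{\psi=t\}}|\nabla\psi|=\int_{\{\psi<t\}}\omega\leq Q$, every interval $J\subset(0,1)$ satisfies
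\begin{equation}\label{band}
\int_{\{\sigma\in J\}}|\nabla\sigma|^2\leq\int_{\{\psi\in J\}}|\nabla\psi|^2\leq Q|J| .
\end{equation}
Recall that $H$ falls by $\nu K$ over a period. We integrate the first equation of \eqref{bern} along $C_t$, and also against $u$ over $D\setminus N_t$. As $\omega\nabla\psi=0$ on $\Sigma_+$, this gives
\begin{equation}\label{flux}
K\leq\oint_{C_t}|\nabla\omega|,\qquad K(1-t)=\int_{D\setminus N_t}\omega^2+\oint_{C_t}\omega|u| .
\end{equation}

The following lemma says that vorticity is nearly constant along streamlines. It is a quantitative form of the starting point of Prandtl--Batchelor theory \cite{B}. From now on,
\[
\tau=\nu^{1/10},\qquad\delta=C_0(\nu Q)^{1/2}\tau^{-1},
\]
with $C_0$ a large absolute constant. By Lemma \ref{crude}, $\delta\leq C\nu^{1/40}$.

\begin{lemma}\label{cross}
Let $\tau\leq t\leq1-2\tau$, and let $v>0$ solve $u\cdot\nabla v=\nu\Delta v$ in $\{t-\tau<\sigma<t+2\tau\}$. Suppose that two paths join $\{\sigma\leq t\}$ to $\{\sigma\geq t+\tau\}$, with $v<a$ on the first and $v>b$ on the second. Then $b\leq e^\delta a$.
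\end{lemma}

\begin{proof}
The function $w=\log v$ solves $u\cdot\nabla w=\nu(\Delta w+|\nabla w|^2)$. Following Moser \cite{M}, we multiply by the square of a cutoff, here of the form $g(\sigma)$, supported where $v$ is positive. The transport term integrates to zero, and so
\begin{equation}\label{logest}
\int g(\sigma)^2|\nabla w|^2\leq4\int g'(\sigma)^2|\nabla\sigma|^2 .
\end{equation}
By \eqref{band}, it follows that $\int_{\{t\leq\sigma\leq t+\tau\}}|\nabla w|^2\leq CQ/\tau$.

We may assume that $\ve:=\min(1,\log(b/a))$ is positive. Choose regular values $t<t_1<t_2<t+\tau$ with $t_2-t_1\geq\tau/2$. After a small perturbation, the paths contain disjoint polygonal arcs crossing the annulus between $C_{t_1}$ and $C_{t_2}$. These cut the annulus into two quadrilaterals; let $R$ be one of them. Let $\beta$ and $\gamma$ be bump functions of integral one, supported in $(\log a,\log a+\ve)$ and $(t_1,t_2)$, with $|\beta^{(k)}|\leq C\ve^{-k-1}$ and $|\gamma^{(k)}|\leq C\tau^{-k-1}$ for $k=0,1$. Then $F=\beta(w)\gamma(\psi)$ vanishes on $\pa R$. Let $\tilde\beta(w)=\int_{-\infty}^w\beta$, which is $0$ on the first arc and $1$ on the second. By Stokes' theorem,
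\[
\Big|\int_RF\,u\cdot\nabla w\Big|=\Big|\oint_{\pa R}\tilde\beta(w)\gamma(\psi)\,\rmd\psi\Big|=1 .
\]
The equation for $w$ and \eqref{band} therefore give
\[
1=\nu\Big|\int_RF|\nabla w|^2-\nabla F\cdot\nabla w\Big|\leq\frac{C\nu}{\ve^2\tau}\,\frac Q\tau+\frac{C\nu}{\ve\tau^2}(Q\tau)^{1/2}\Big(\frac Q\tau\Big)^{1/2}\leq\frac{C\nu Q}{\ve^2\tau^2}.
\]
Thus $\ve\leq\delta<1$, as claimed.
\end{proof}

We apply this where the vorticity is positive. Define the nonincreasing function $M(t)=\max_{\{\sigma\geq t\}}\omega$.

\begin{lemma}\label{lower}
Suppose that $\omega>0$ in $D\cap\{\sigma<T\}$, where $\tau^{1/2}\leq T\leq1$. Then
\begin{alignat}{2}
\omega&\geq e^{-\delta}M(\sigma+\tau)&&\text{on }\{2\tau\leq\sigma\leq T-2\tau\},\label{harn}\\
K&\leq\frac{2M(t)}{s^2}\int_{\{t-s\leq\sigma\leq t+2s\}}|\nabla\sigma|^2\qquad&&\text{if }0<s<t\text{ and }t+2s<T,\label{KM}\\
m&:=\min_{\{2\tau\leq\sigma\leq T/2\}}\omega\geq cTK^{1/2}.\label{mlow}
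\end{alignat}
\end{lemma}

\begin{proof}
Let $\sigma(z)=t\in[2\tau,T-2\tau]$, $a>\omega(z)$ and $0<b<M(t+\tau)$. By \eqref{paths}, a path on which $\omega>b$ joins $\Sigma_-$ to $\{\sigma\geq t+\tau\}$, and a path on which $\omega<a$ joins $z$ to $\Sigma_-$ or to $\Sigma_+$. Accordingly, both paths cross $\{\tau\leq\sigma\leq2\tau\}$, or both cross $\{t\leq\sigma\leq t+\tau\}$. Lemma \ref{cross} gives \eqref{harn}.

By \eqref{flux}, $Ks\leq M(t)\int_{\{t\leq\sigma\leq t+s\}}|\nabla\log\omega||\nabla\sigma|$, and \eqref{KM} follows from \eqref{logest}. Taking $t=T/2+\tau$ and $s=T/8$, and using \eqref{band}, we find $M(T/2+\tau)\geq cTK/Q$. With \eqref{harn}, this is \eqref{mlow}.
\end{proof}

We come to the unique continuation estimate. It takes the place of the Carleman inequality in \cite{DG}.

\begin{prop}[No dead water]\label{dead}
In the setting of Lemma \ref{lower}, let $z_0\in\overline D\setminus I$ and $\rho\geq4\tau^{1/3}m^{-1/2}$. Then
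\[
\max\{\sigma(z):z\in\overline D,\ |z-z_0|\leq2\rho\}\geq\min\big(T/2,\ m\rho^2/4\big).
\]
\end{prop}

\begin{proof}
Fix a regular value $t\in(3\tau,4\tau)$. Put $A=m/t$ and $r=\tau^{1/3}m^{-1/2}$, so that $Ar^2\geq\frac14\tau^{-1/3}$. By \eqref{mlow} and Lemma \ref{crude}, $r$ lies between two fixed positive powers of $\nu$. Write $B_s=B(z_0,s)$. We claim that $\psi(z_1)\geq t$ at some $z_1\in B_{4r}$.

If not, then $\sigma(z_0)=\psi(z_0)\in[0,t)$ and $B_{4r}$ misses $C_t$, so $B_{4r}\cap D\subset N_t$. In $N_t$,
\[
(\nu\Delta-u\cdot\nabla)(\omega-A\psi)=-\nu A\omega\leq0,
\]
and $\omega-A\psi\geq0$ on $\pa N_t$. Hence $\omega\geq A\psi$ in $N_t$, and the extended function satisfies $\Delta\psi\geq A\psi_+$ in $B_{4r}$. Comparison with the radial solution of $\Delta v=Av$ on discs of radius $r$ gives $\psi\leq C\exp(-c\tau^{-1/6})$ in $B_{3r}$. Since $\psi(z_0)\geq0$, the mean value inequality gives $\int_{B_{3r}}|\psi|\leq2\int_{B_{3r}}\psi_+$, which is smaller than every power of $\nu$. Interpolating with $|\nabla^2\psi|\leq\nu^{-N}$, we obtain $|u|\leq\nu$ in $B_{2r}$.

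Thus $\omega>0$ solves $\Delta\omega=\nu^{-1}u\cdot\nabla\omega$ in $B_{2r}\cap D$ with drift bounded by one. At scale $r$ the wall is nearly straight, so there is a disc $B'\subset B_{r/3}\cap D$ of radius $r/16$ at distance at least $r/16$ from $\Sigma_-$. Let $\lambda=\inf_{B'}\omega>0$ and $d(z)=\min(r,\operatorname{dist}(z,\Sigma_-))$. Harnack's inequality along a chain of discs gives, for an absolute constant $k$,
\[
A\psi_+\leq\omega\leq C\lambda(r/d)^k\qquad\text{in }B_r\cap D .
\]
For every $q>0$, a subharmonic function obeys $\sup_{B_{r/2}}\psi\leq C_q(r^{-2}\int_{B_r}\psi_+^q)^{1/q}$, see \cite[Theorem 9.20]{GT}. With $q=1/(2k)$, this yields $\sup_{B_{r/2}}\psi\leq C\lambda/A$. By Green's representation formula at $z_0$,
\[
c\lambda r^2\leq\frac1{2\pi}\int_{B_{r/2}}\log\frac{r}{2|z-z_0|}\,\Delta\psi\leq\sup_{B_{r/2}}\psi-\psi(z_0)\leq\frac{C\lambda}A .
\]
This contradicts $Ar^2\geq\frac14\tau^{-1/3}$, and proves the claim.

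We conclude with the nondegeneracy argument from the obstacle problem \cite{C}. For any $\kappa>0$,
\begin{equation}\label{growth}
\text{if $\psi(z_1)>2\tau$ and $\Delta\psi\geq\kappa$ in $B(z_1,\rho)\cap\{\psi>2\tau\}$, then }\sup_{B(z_1,\rho)}\psi\geq\kappa\rho^2/4 .
\end{equation}
Indeed, $\psi-\psi(z_1)-\kappa|z-z_1|^2/4$ is subharmonic on that set, vanishes at $z_1$ and is negative where $\psi=2\tau$, so it is nonnegative somewhere on $\pa B(z_1,\rho)$. If $\sigma<T/2$ on $B_{2\rho}\cap\overline D$, then \eqref{growth} applies with $\kappa=m$.
\end{proof}

We now prove Theorem \ref{thm1}, and assume (A) until that proof is complete. We write $a\lesssim b$ for $a\leq C|\log\nu|^Cb$. The reflection $y\mapsto-y$, $\psi\mapsto1-\psi$, $\omega\mapsto-\omega$ preserves (A), so each statement above has a counterpart at the upper wall. In the absence of symmetry, we first have to find out where $\omega$ changes sign.

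\begin{lemma}\label{sign}
There is $t_*$ such that, in $D$, $\omega>0$ where $\psi<t_*$ and $\omega<0$ where $\psi>t_*+5\tau$. Moreover,
\[
T:=\min(t_*,\ 1-t_*-5\tau)\gtrsim1 .
\]
\end{lemma}

\begin{proof}
Since $\int_D\omega=0$, the vorticity takes both signs. Let $t_*$ be the infimum of $\psi$ on $\{\omega<0\}$. Suppose that $\omega>0$ at a point where $\psi>t_*+5\tau$. Then
\[
M_+=\max_{\{\psi\geq t_*+2\tau\}}\omega\qquad\text{and}\qquad M_-=\max_{\{\psi\leq t_*+3\tau\}}(-\omega)
\]
are both positive. Apply Lemma \ref{cross} with $t=t_*+\tau$ and $v=\omega+\lambda$, for any $\lambda>M_-$. By \eqref{paths}, the band is crossed by a path on which $\omega<0$, and by paths on which $\omega$ exceeds any given number below $M_+$. Hence $M_+\leq(e^\delta-1)M_-$. Taking instead $t=t_*+3\tau$ and $v=\lambda-\omega$ with $\lambda>M_+$, we get $M_-\leq(e^\delta-1)M_+$. As $\delta$ is small, this is absurd. So $\omega$ has the stated signs in the weak sense. They are strict by the strong maximum principle, because the two regions are connected and $\nabla\omega\not\equiv0$ on each $C_t$ by \eqref{flux}.

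We show next that if $\omega>0$ on $D\cap\{\psi<T'\}$ for some $T'\geq0.49$, then $1-T'\gtrsim1$. This suffices: one of $t_*$ and $1-t_*-5\tau$ is at least $0.49$, and the claim, reflected if necessary, bounds the other from below. Let $\omega_-=\max(-\omega,0)$. By \eqref{flux}, $\int\omega_-^2\leq K(1-T')$, so it is enough to prove that $K\lesssim\int\omega_-^2$.

By \eqref{KM}, \eqref{band} and Lemma \ref{crude}, $c\leq M(0.3)\leq M(0.1)\leq C\nu^{-N}$. So for $s=c/|\log\nu|$ there is an interval $[t,t+5s]\subset[0.1,0.3]$ with $\Lambda:=M(t)\leq2M(t+5s)$. By \eqref{harn}, $\omega\geq\Lambda/4$ on $\{2\tau\leq\psi\leq t+4s\}$. Let $\mathcal B=\{t-s\leq\psi\leq t+2s\}$, $\ell=5\Lambda^{-1/2}$ and $z\in\mathcal B$. By \eqref{growth} and $\psi\leq1$, the disc $B(z,\ell)$ contains a point where $\psi\geq t+4s$. Since $\psi$ is nondecreasing in $y$, it oscillates by at least $2s$ on each circle about $z$ of radius between $\ell$ and $2\ell$. Thus $\int_{B(z,2\ell)}|\nabla\psi|^2\geq cs^2$. The lift of $\mathcal B$ is connected and unbounded, so for $L\geq2\ell$ the disc $B(z,L)$ contains at least $cL/\ell$ disjoint discs of this kind. For an upper bound, test $\Delta\psi=\omega$ with $\psi$ times the square of a cutoff. Together these give
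\[
cs^2L/\ell\leq E(z):=\int_{B(z,L)}|\nabla\psi|^2\leq C_1+2\int_{B(z,2L)}\omega_- ,
\]
with $C_1\geq1$. Take $L=C\ell/s^2$ with $C$ so large that $E(z)\geq2C_1$. Then $E(z)\leq E(z)^2\leq CL^2\int_{B(z,2L)}\omega_-^2$. We sum over a maximal $L$-separated subset of the lift of $\mathcal B$, and average over many periods. With \eqref{KM}, the result is
\[
K\lesssim\Lambda\int_{\mathcal B}|\nabla\psi|^2\lesssim\Lambda L^2\int_D\omega_-^2\lesssim\int_D\omega_-^2 .\qedhere
\]
\end{proof}

Lemma \ref{lower} and Proposition \ref{dead} now apply at both walls, with $T\gtrsim1$ and $m\gtrsim K^{1/2}$. To use them, we consider the vorticity carried through a vertical section below a given streamline,
\[
G(x,t)=\int_{\{y\,:\,\psi(x,y)<t\}}\omega u_1\,\rmd y,\qquad G_1(x)=G(x,1).
\]
From the identity
\begin{equation}\label{kin}
\omega u_1=-\pa_x(u_1u_2)+\tfrac12\pa_y(u_1^2-u_2^2)
\end{equation}
and the no-slip condition, integration against $1$ and against $y$ gives
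\begin{equation}\label{virial}
G_1=-\pa_x\int u_1u_2\,\rmd y,\qquad\int_DG(x,\psi)=\frac12\int_D(u_1^2-u_2^2)+\int_\T h_+G_1\,\rmd x .
\end{equation}

We also need that $G$ varies slowly in $x$. For $g\in C_c^\infty(0,1)$ with $0\leq g\leq1$, put $G_g(x)=\int g(\psi)\omega u_1\,\rmd y$ and $\Gamma_g=\|\Delta(g(\psi))\|_{L^2}$. Multiplying the vorticity equation by $g(\psi)$ and integrating in $y$,
\[
(G_g-\nu R_g)'=\nu\int\omega\,\Delta(g(\psi))\,\rmd y,\qquad R_g:=\int\big(g(\psi)\pa_x\omega-\omega\,\pa_x(g(\psi))\big)\rmd y .
\]
Let $\Phi''(s)=(1+|s|)^{-1}$ with $\Phi(0)=\Phi'(0)=0$, so that $0\leq\Phi(\omega)\lesssim|\omega|$ by Lemma \ref{crude}. Testing the vorticity equation with $g(\psi)\Phi'(\omega)$ gives $\int g(\psi)\Phi''(\omega)|\nabla\omega|^2=\int\Phi(\omega)\Delta(g(\psi))\lesssim K^{1/2}\Gamma_g$. We also have $\|\nabla(g(\psi))\|_{L^2}^2\leq C\Gamma_g$. By Cauchy--Schwarz,
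\begin{equation}\label{slow}
\|(G_g-\nu R_g)'\|_{L^1(\T)}\leq\nu K^{1/2}\Gamma_g,\qquad\|R_g\|_{L^1(\T)}\lesssim K^{1/2}\Gamma_g^{1/2}.
\end{equation}
To remove the cutoff, let $k(x)=\int|\nabla u|^2\rmd y$. Integrating $\pa_y(u_1^{3/2})$ from either wall shows that $u_1^3\leq Ck\min(\psi,1-\psi)$. Hence, for measurable $J\subset[0,1]$,
\begin{equation}\label{cut}
\int_{\{y\,:\,\psi\in J\}}|\omega|u_1\,\rmd y\leq Ck(x)^{2/3}|J|^{1/2}\sup_{t\in J}\min(t,1-t)^{1/6}.
\end{equation}

We can now rule out boundary layers and thin jets, up to logarithmic factors.

\begin{prop}\label{bounded}
In case (A), $K\lesssim1$.
\end{prop}

\begin{proof}
We first estimate $G_1$. Let $t=\nu^{1/30}K^{-1/4}$ and $\eta=\nu^{-1/30}K^{-1/6}$. Let $g$ be a standard cutoff, equal to $1$ on $[2t,1-2t]$ and supported in $[t,1-t]$. By \eqref{L4}, $\Gamma_g\leq CK^{1/2}/t$, and by \eqref{cut}, $\|G_1-G_g\|_{L^1}\leq C(tK)^{2/3}$. Mollify $G_1$ at scale $\eta$. By \eqref{virial} and \eqref{third}, the mollification has $L^1$ norm at most $CK^{1/3}/\eta$. We estimate the remainder by \eqref{slow}, and use $K\leq C\nu^{-3/2}$:
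\begin{equation}\label{G1}
\begin{aligned}
\|G_1\|_{L^1}&\lesssim\frac{K^{1/3}}\eta+(tK)^{2/3}+\frac{\eta\nu K}t+\frac{\nu K^{3/4}}{t^{1/2}}\\
&=K^{1/2}\big(\nu^{1/30}+\nu^{1/45}+\nu^{14/15}K^{7/12}+\nu^{59/60}K^{3/8}\big)\lesssim\nu^{1/45}K^{1/2}.
\end{aligned}
\end{equation}

Next, we claim that $G(x,t)+|G_1(x)|$ is nonnegative for all $t$, and is $\gtrsim K^{1/2}$ for $t\in[T/4,1-T/4]$. For $t\leq t_*$ this follows from Lemma \ref{sign} and \eqref{mlow}. For $t\geq t_*+5\tau$ it follows in the same way, on integrating down from the upper wall. For the remaining values, let $a,e,b$ be the integrals of $|\omega|u_1$ over the parts of the section where $\psi$ lies below, in and above $[t_*,t_*+5\tau]$. By \eqref{harn} and its reflection, $|\omega|\leq C(a+b)/T$ on the middle part, so $e\leq(a+b)/10$. Since $b\leq a+e+|G_1|$, we get $9e\leq2a+|G_1|$. Thus $G+|G_1|\geq a-e+|G_1|\geq a/2\gtrsim K^{1/2}$, proving the claim.

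Let $\mathcal M=\{T/4\leq\psi\leq1-T/4\}$. By the claim, \eqref{virial}, \eqref{third} and \eqref{G1},
\begin{equation}\label{area}
|\mathcal M|\lesssim K^{-1/6}+\nu^{1/45}.
\end{equation}
On the other hand, by Proposition \ref{dead} and its reflection, there is $\rho\lesssim K^{-1/4}$ such that every disc of radius $\rho$ in $D$ contains a point where $\psi\geq T/2$ and a point where $\psi\leq1-T/2$. It then contains a point where both hold. If $\rho$ exceeds a small constant, then $K\lesssim1$. If not, $D$ contains $c\rho^{-2}$ disjoint such discs. By \eqref{L4}, $\int|\nabla\psi|^4\leq CK\rho^2$ on at least half of them, and on these Morrey's inequality gives $|\psi(z)-\psi(z')|\lesssim(|z-z'|/\rho)^{1/2}$. Each of them therefore meets $\mathcal M$ in area $\gtrsim\rho^2$. So $|\mathcal M|\gtrsim1$, and \eqref{area} gives $K\lesssim1$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm1}.} Assume (A). We show that $\psi$ is nearly independent of $x$. Let $W(t)=\int_\T G(x,t)\,\rmd x$ and $\kappa=\nu^{1/4}$. Choose at most $C/\kappa$ cutoffs $g\in C_c^\infty(0,1)$, with $|g'|\leq C/\kappa$ and $|g''|\leq C/\kappa^2$, so that each $\mathbf 1_{[0,t]}$ agrees with one of them outside a set of measure $C\kappa$. By Proposition \ref{bounded} and \eqref{L4}, $\Gamma_g\lesssim\kappa^{-2}$. By \eqref{slow}, each $G_g$ differs from its mean by $\lesssim\nu\kappa^{-2}$ in $L^1$. Summing over $g$ and using \eqref{cut},
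\begin{equation}\label{GW}
\int_\T\sup_{t}|G(x,t)-W(t)|\,\rmd x\lesssim\kappa^{1/2}+\nu\kappa^{-3}\lesssim\nu^{1/8}.
\end{equation}

For almost every $(x,t)$ there is a unique $y$ with $\psi(x,y)=t$, and $v(x,t):=u_1(x,y)>0$. Let $n=\nabla\psi/|\nabla\psi|$. Integrating \eqref{kin} over $N_t$ gives
\[
W(t)=\frac12\oint_{C_t}|u|^2n_2\,\rmd s\geq\frac12\int_\T v^2\,\rmd x .
\]
We change variables on each vertical line, and use $\int_\T v^2\int_\T v^{-1}\geq(\int_\T v)^2\int_\T v^{-1}\geq\int_\T v$. This yields
\[
\int_DW(\psi)\geq\int_0^1W(t)\int_\T\frac{\rmd x}v\,\rmd t\geq\frac12\int_0^1\!\!\int_\T v\,\rmd x\,\rmd t=\frac12\int_Du_1^2 .
\]
Compare this with \eqref{virial}. Since $W(1)=0$, the bound \eqref{GW} controls $G_1$ as well, and we arrive at
\[
\int_D|\pa_x\psi|^2=\int_Du_2^2\lesssim\nu^{1/8}.
\]

After a reflection, we may assume that $h_-$ is not constant. Every horizontal line below $y=\max h_-$ contains a zero of the extended $\psi$, so $\int\psi^2\lesssim\nu^{1/8}$ over that region. Apply Proposition \ref{dead} at a lowest point of $\Sigma_-$, with $4\rho=\max h_--\min h_-$. It gives a point, at distance at least $2\rho$ below that line, where $\psi\gtrsim1$. By \eqref{L4} and Morrey's inequality, $\|\psi\|_{C^{1/2}}\lesssim1$, so the same integral is $\gtrsim1$. This is impossible for small $\nu$. \qed

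\medskip
In case (B) the streamlines need not be graphs, and islands away from the wall are not excluded in advance. For the rigidity step we use instead an isoperimetric argument of the kind introduced by Lions \cite{L}.

\begin{prop}\label{flat}
In case (B), $\max h-\min h\leq C\tau^{1/24}$.
\end{prop}

\begin{proof}
Lemma \ref{lower} and Proposition \ref{dead} hold with $T=1$. The function $\psi$ lies below the harmonic function with the same boundary values, so $\sigma\leq1/4$ within a fixed distance of $\Sigma_-$. Proposition \ref{dead} then gives $m\leq C$. By \eqref{mlow},
\[
K\leq C,\qquad Q\leq C,\qquad m\geq c,\qquad\delta\leq\tau .
\]
By \eqref{kin} and Cauchy--Schwarz,
\begin{equation}\label{axis}
\int_D\omega u_1=\frac12\int_{\Sigma_+}u_1^2\geq\frac12\Big(\int_{\Sigma_+}u_1\Big)^2=\frac{Q^2}2 .
\end{equation}
We will compute both sides along streamlines, and find that \eqref{axis} can hold only if these are nearly straight.

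First we discard the islands. Let $\zeta=\sigma-\psi$, which vanishes outside $I$ and has gradient $-\nabla\psi$ in $I$. Then $\int_{\{0<\zeta<3\tau\}}|\nabla\psi|^2=\int_D\min(\zeta,3\tau)\,\omega\leq C\tau$, so $|\omega u_1|$ has integral at most $C\tau^{1/2}$ over $\{0<\zeta<3\tau\}$. By Lemma \ref{lines}, $x$ has a single-valued branch on each component of $I$. On a component of $\{\zeta>\tau\}$, its range has length at most $C/\tau$, because each vertical segment of $I$ through that component carries $\int|\pa_y\psi|\,\rmd y\geq\tau$. Subtracting constants, we obtain a function $\tilde x$ on $\{\zeta>\tau\}$ with $\nabla\tilde x=e_1$ and $|\tilde x|\leq C/\tau$. Let $\chi$ be a cutoff equal to $0$ on $[0,2\tau]$ and to $1$ on $[3\tau,\infty)$. The function $\phi=\tilde x\chi(\zeta)$ is smooth and compactly supported in $I$. It satisfies $u\cdot\nabla\phi=u_1\chi(\zeta)$, and $\|\Delta\phi\|_{L^2}\leq C\tau^{-3}$ since $\|u\|_{H^1}\leq C$. The vorticity equation gives $|\int\omega u_1\chi(\zeta)|=\nu|\int\omega\Delta\phi|\leq C\nu\tau^{-3}$. Altogether,
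\[
\Big|\int_I\omega u_1\Big|\leq C\tau^{1/2}.
\]

Let $\ell(t)\geq1$ be the length of $C_t$, and let $\mu(t)=e^{-\delta}M(t+\tau)$. By \eqref{harn}, $\mu(t)\leq\omega\leq M(t)$ on $C_t$ for $2\tau\leq t\leq1-2\tau$. With $n=\nabla\psi/|\nabla\psi|$ we have $\int_{D\setminus I}\omega u_1=\int_0^1\oint_{C_t}\omega n_2$ and $\oint_{C_t}n_2=1$. By \eqref{band} and Cauchy--Schwarz, the levels outside $J=[4\tau,1-2\tau]$ contribute at most $C\tau^{1/2}$. Hence
\begin{equation}\label{up}
\int_D\omega u_1\leq\int_J\big(\mu+(M-\mu)\ell\big)\,\rmd t+C\tau^{1/2}.
\end{equation}
The circulation $q(t)=\oint_{C_t}|u|=\int_{N_t}\omega\leq Q$ is nondecreasing. For almost every $t\in[2\tau,1-2\tau]$, it satisfies $qq'\geq\oint_{C_t}|u|\oint_{C_t}\omega/|u|\geq\mu\ell^2$. Thus
\begin{equation}\label{down}
\frac{Q^2}2\geq\frac{q(t)^2}2\geq\int_{2\tau}^t\mu\ell^2 .
\end{equation}
Similarly, $\int_0^1\ell^2\leq\int_0^1q(t)\oint_{C_t}|u|^{-1}\leq Q|D|\leq C$.

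For a regular $t\in(5\tau/2,3\tau)$, \eqref{flux} and \eqref{down} give $K\geq\mu(t)q(t)\geq c\tau^{1/2}M(4\tau)^{3/2}$. So $M(4\tau)\leq C\tau^{-1/3}$, and as $M$ is nonincreasing,
\[
\int_J(M-\mu)^2\leq\int_J(M^2-\mu^2)\leq(\tau+2\delta)M(4\tau)^2\leq C\tau^{1/3}.
\]
Combining \eqref{axis}, \eqref{up} and \eqref{down}, we find $\int_J\mu(\ell^2-1)\leq C\tau^{1/6}$. We saw in the proof of \eqref{mlow} that $\mu\geq c$ for $t\leq1/2$, and therefore
\begin{equation}\label{short}
\int_{4\tau}^{1/2}(\ell^2-1)\,\rmd t\leq C\tau^{1/6}.
\end{equation}

Let $\rho=\tau^{1/24}$, and let $z_0$ be a lowest point of $\Sigma_-$. By Proposition \ref{dead}, there is a point within $2\rho$ of $z_0$ where $\sigma\geq2s$, with $s=c\rho^2$. By \eqref{short}, some regular $t\in(s,2s)$ has $\ell(t)^2-1\leq C\rho^2$. A loop which winds once around $\T$ and has vertical extent $d$ has length at least $(1+4d^2)^{1/2}$, so $C_t$ has vertical extent at most $C\rho$. But $C_t$ passes within $2\rho$ of $z_0$, and it also passes over the highest point of $\Sigma_-$.
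\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm2}.} By enlarging $C$ we may assume that $\nu$ is small. Since $\tau^{1/24}=\nu^{1/240}$, Proposition \ref{flat} shows that $u$ separates. We keep the half-channel and the normalization of (B). Near a point of $\Sigma_-$ where $\omega<0$ we have $\psi<0$, so $\psi_*:=\min\psi<0$. Suppose that the level set of a regular value $t\in(\psi_*,0)$ has a non-contractible component. The computation giving \eqref{flux}, carried out between this component and $\Sigma_+$, shows that
\[
K(1-t)\leq K+\|\omega\|_{L^\infty}\int_{\{\psi=t\}}|\nabla\psi|=K+\|\omega\|_{L^\infty}\int_{\{\psi<t\}}\Delta\psi .
\]
As $t\downarrow\psi_*$, the last integral tends to zero, because $\Delta\psi=0$ almost everywhere on $\{\psi=\psi_*\}$. The inequality thus fails for $t$ close to $\psi_*$. For all regular values $t$ in that range, every component of $\{\psi=t\}$ is an island. \qed

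\end{document}
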